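\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ua}{u_{\mathrm{app}}}
\newcommand{\ur}{u_{\mathrm{rem}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Taylor dispersion for every steady periodic flow,\\ with the optimal onset time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A solute carried along a pipe eventually spreads like a Gaussian, with a diffusivity $D_\nu$ that can be far larger than the molecular diffusivity $\nu$. We prove this, uniformly in the P\'eclet number, for every steady periodic incompressible flow in every smooth periodic pipe, channel or porous medium. In two dimensions the solution operator is within $C(\nu t)^{-1/2}$ of the Gaussian one, and $C$ depends on the domain alone. In three dimensions the same holds with the time $1/\nu$ replaced by $\nu^{-1}(1+U^2/\nu D_\nu)^{1/5}$, where $U$ is the maximal speed. This onset time is optimal. We also obtain local limit and Berry--Esseen theorems with flow-independent constants. The solution is split into slow modes, given by a convergent expansion, and an exponentially small remainder. The remainder is controlled by a resolvent estimate, which in the plane rests on a topological argument.
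\end{abstract}

\section{Introduction}

Dye released into a pipe is stretched by the flow and moved across streamlines by molecular diffusion. Taylor \cite{Taylor} found that the two effects combine into a diffusion along the pipe, with a coefficient of order $1/\nu$ when the molecular diffusivity $\nu$ is small. He also predicted when this description becomes accurate: once the dye has had time to diffuse across the pipe, that is, for $t\gg1/\nu$. Aris \cite{Aris} refined the calculation of the coefficient, and Brenner \cite{Brenner} extended it to periodic geometries such as corrugated channels and porous media. There the flow has eddies, stagnant pockets and thin boundary layers, and the calculation does not say how long one must wait for the Gaussian. Our aim is to answer that question for all steady periodic flows at once. For parallel shear flows, Taylor's prediction was proved by Beck, Chaudhary and Wayne \cite{BCW}. We discuss this and other earlier work at the end of the section.

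Let $d\ge2$ and $1\le m\le d$. We identify $\R^m$ with $\R^m\times\{0\}\subset\R^d$ and write $x'$ for the projection of $x$ onto it. The fluid fills a connected open set $\Omega\subset\R^d$ with smooth, possibly empty, boundary. We assume that $\Omega$ is invariant under $\Z^m$ and bounded in the other $d-m$ directions. Pipes and channels have $m=1$, while porous media and the whole space have $m=d$. A \emph{flow} is a smooth, $\Z^m$-periodic, divergence-free vector field on $\overline\Omega$ that is tangent to $\partial\Omega$. The concentration in a flow $V$ satisfies
\begin{equation}\label{E:orig}
u_t+V\cdot\nabla u=\nu\Delta u,\qquad \partial_nu|_{\partial\Omega}=0,\qquad u|_{t=0}=u_0 .
\end{equation}
With $T=\nu t$ and $b=V/\nu$ this becomes
\begin{equation}\label{E:scaled}
u_T=Lu,\qquad L=\Delta-b\cdot\nabla .
\end{equation}
An estimate for \eqref{E:scaled} that is uniform in $b$ is therefore uniform in both $V$ and $\nu$.

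Let $M=\overline\Omega/\Z^m$, let $\av\cdot$ be the average over $M$, and let $\bar b=\av{b'}$. For $k\in\R^m$ the corrector $\chi_k$ is the periodic function of mean zero for which
\begin{equation}\label{E:cell}
h_k=k\cdot x+\chi_k\quad\text{satisfies}\quad Lh_k=-k\cdot\bar b,\qquad \partial_nh_k|_{\partial\Omega}=0 .
\end{equation}
The effective diffusivity is the symmetric $m\times m$ matrix $D$ defined by $k\cdot Dk=\av{|\nabla h_k|^2}$. In the original variables it is $D_\nu=\nu D$. For a shear flow with profile $v$ this is Taylor's coefficient $\nu+\nu^{-1}\|v-\av v\|_{H^{-1}}^2$. Its role can be read off from the identity
\[
Le^{ih_k}=\big(-ik\cdot\bar b-|\nabla h_k|^2\big)e^{ih_k}.
\]
If $|\nabla h_k|^2$ could be replaced by its average, then $e^{ih_k}$ would evolve exactly like a Fourier mode of the heat equation with drift $\bar b$ and diffusivity $D$.

We will show that this picture is correct as soon as $T\gg\Lambda$, where
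\begin{equation}\label{E:Lambda}
\Lambda=\Big(1+\frac{\|b\|_{\infty}^2}{D_{\min}}\Big)^{\frac{d-2}{d+2}}
\end{equation}
and $D_{\min}$ is the least eigenvalue of $D$. In the plane $\Lambda=1$, so Taylor's time scale is valid for every flow. In a three-dimensional pipe it is valid whenever $D_\nu$ has Taylor's size $\|V\|_\infty^2/\nu$. It is not valid for all three-dimensional flows: some need a time longer by the factor $\mathrm{Pe}^{2/5}$, where $\mathrm{Pe}=\|b\|_\infty$, and none needs more.

There are two difficulties. The first is that $\nabla h_k$ may concentrate on very small sets. We need to bound $\chi_k$, and the integral of $|\nabla h_k|^2$ along particle paths, in terms of $D$. When the flow has a net flux, the maximum principle gives only one side of such a bound. In the plane we get the other side by showing that a deep extremum of $h_k$ costs a proportionate amount of Dirichlet energy.

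The second difficulty is to exclude other slowly decaying modes. Such a mode could oscillate in time at an arbitrarily high frequency, and no general hypocoercive structure is available to rule it out. We show that its phase would be an approximate solution of \eqref{E:cell}, which forces $k\cdot Dk$ to be small. In the plane this requires proving that the mode has no zeros.

The results are stated in \S\ref{S:setup}. In \S\ref{S:low} we bound the corrector and construct the slow modes. In \S\ref{S:rem} we prove that everything else decays exponentially, and in \S\ref{S:opt} we show that $\Lambda$ cannot be improved.

We now describe earlier work. For a fixed shear flow, \cite{BCW} obtained the Gaussian asymptotics uniformly in $\nu$ by center manifolds and hypocoercivity, making rigorous the approach of Mercer and Roberts \cite{MR}. We keep their division into an approximate solution and a remainder. Coti Zelati and Gallay \cite{CZG} proved optimal decay rates for shear flows, and we follow them in using Wei's theorem \cite{Wei} to pass from the resolvent to the semigroup. Both papers use the invariance of the flow under all translations along the pipe. For one fixed periodic flow, the central limit theorem and heat kernel asymptotics are classical \cite{Bh,Norris}, with constants that depend on $b$. Bloch waves were used for operator-norm homogenization in \cite{BS}, and for dispersion in modulated channels in \cite{Ding}. Waiting times for the central limit theorem as $\nu\to0$ were studied by Fannjiang \cite{F}. For planar cellular flows, the transition to the homogenized regime is described in \cite{IKNR,HKP,HIKNP}.

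The closest flow-independent results that we know are those of Ryzhik and Zlato\v s \cite{RZ} and Zlato\v s \cite{Z} on reaction fronts. They concern mean-zero flows in the whole space. In the plane, \cite{RZ} proves $\|\chi_k\|_\infty^2\le Ck\cdot Dk$ and approximates the principal eigenvalue for real exponential weights. In \cite{Z} a lower bound is proved for the spreading at finite times, and the front speed estimates are shown to fail for $d\ge3$. We borrow two ideas from \cite{RZ}, which builds on \cite{NR}: combining the maximum principle with small oscillation along lines, and comparing the logarithm of an eigenfunction with $h_k$. Those papers work with positive solutions and do not give a Gaussian approximation. To our knowledge the theorems below are new even for mean-zero flows in $\R^2$.

\section{Set-up and statement of main results}\label{S:setup}

\emph{Throughout, $C,c,c_0,\dots$ are positive constants that depend only on $\Omega$.} The same applies to constants implied by $O(\cdot)$ and $\asymp$. In particular, the smoothness of $b$ is used only qualitatively. The Gaussian approximation of $u$ is
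\[
\bar u(x,T)=\int_\Omega G_T(x'-y')u_0(y)\,dy,\qquad
G_T(z)=\frac{\exp\big(-(z-\bar bT)\cdot D^{-1}(z-\bar bT)/4T\big)}{|M|\,(4\pi T)^{m/2}\sqrt{\det D}} .
\]

\begin{Theorem}\label{T:main}
For every flow $b$ and every $u_0\in L^2(\Omega)$, the solution of \eqref{E:scaled} is a sum $u=\ua+\ur$ of two solutions, defined in \eqref{E:split}, with the following properties.
\begin{enumerate}
\item The function $\ua$ is a superposition of exact modes $e^{\lambda(k)T}\theta_k(x)$, one for each $k$ with $\Lambda\,k\cdot Dk\le c_0^2$. Their rates are given by a convergent series of homogeneous polynomials,
\[
\lambda(k)=-ik\cdot\bar b-k\cdot Dk+\sum_{n\ge3}\lambda_n(k),\qquad |\lambda_n(k)|\le C^n\Lambda^{\frac n2-1}(k\cdot Dk)^{\frac n2}.
\]
For $T\ge1$,
\[
\|\ua(T)-\bar u(T)\|_{L^2(\Omega)}\le C\sqrt{\Lambda/T}\;\|u_0\|_{L^2(\Omega)} .
\]
\item For $T\ge0$,
\[
\|\ur(T)\|_{L^2(\Omega)}\le Ce^{-cT/\Lambda}\|u_0\|_{L^2(\Omega)} .
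\]
\end{enumerate}
\end{Theorem}

The next theorem concerns a localized drop. Let $p_T(\cdot,y)$ be the solution with $u_0=\delta_y$. Given $\mathbf e\in\R^m\setminus\{0\}$, let $\mathcal F_{T,y}(z)$ be its mass in the region
\[
\big\{x\in\Omega:\ \mathbf e\cdot(x-y-\bar bT)\le z\sqrt{2T\,\mathbf e\cdot D\mathbf e}\big\}.
\]
Let $\mathcal N$ be the standard normal distribution function.

\begin{Theorem}\label{T:drop}
For every flow $b$ and every $T\ge1$ the following hold.
\begin{enumerate}
\item For $p=2$ and $p=\infty$,
\[
\|u(T)-\bar u(T)\|_{L^p(\Omega)}\le C\Big[\sqrt{\Lambda/T}\,\big(T^m\det D\big)^{-\frac12(1-\frac1p)}+e^{-cT/\Lambda}\Big]\|u_0\|_{L^1(\Omega)} .
\]
\item For all $y\in\Omega$ and all $\mathbf e$, $\ \sup_z|\mathcal F_{T,y}(z)-\mathcal N(z)|\le C\sqrt{\Lambda/T}$.
\end{enumerate}
\end{Theorem}

Undoing the scaling in Theorem \ref{T:main}, and using $D_{\min}\ge c$ from \eqref{E:Dlow}, gives the following.

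\begin{Corollary}
For every flow $V$, every $\nu>0$ and every $t\ge1/\nu$, the solution of \eqref{E:orig} satisfies
\[
\|u(t)-\bar u(t)\|_{L^2(\Omega)}\le C\sqrt{\frac{\Lambda}{\nu t}}\;\|u_0\|_{L^2(\Omega)} ,
\]
where the Gaussian has drift $\av{V'}$ and diffusivity $D_\nu$. Here $\Lambda=1$ if $d=2$, and $\Lambda\le C(1+\|V\|_\infty/\nu)^{2/5}$ if $d=3$.
\end{Corollary}

For $d\ge3$ the factor $\Lambda$ is optimal over the whole range of speeds and diffusivities.

\begin{Theorem}\label{T:opt}
Let $d\ge3$ and let $\Omega=\R\times\Sigma$ be a straight pipe. Whenever $A>0$ and $1\le D_*\le cA^2$, there is a flow with $\|b\|_\infty\asymp A$ and $D\asymp D_*$ such that
\[
\sup_{y,z}|\mathcal F_{T,y}(z)-\mathcal N(z)|\ge c\sqrt{\Lambda/T}\qquad\text{for all }T\ge C\Lambda .
\]
\end{Theorem}

\begin{Remark}
Let $m=1$, and let $\psi$ be a smooth periodic function with $V\cdot\nabla\psi=0$. Multiplying \eqref{E:cell} by $\psi$ gives $\av{\psi(V_1-\av{V_1})}^2\le\nu D_\nu\av{|\nabla\psi|^2}$. If the left side is nonzero, then $\Lambda$ stays bounded as $\nu\to0$. This applies to every non-constant shear flow, with $\psi=V_1$. Theorem \ref{T:drop}(i) with $p=2$ then gives the rate $T^{-3/4}$ of \cite{BCW}. The energy estimate also shows that the solution with datum $\psi$ obeys $\av{|u(t)-\psi|^2}\le\frac12\nu t\av{|\nabla\psi|^2}$. So structure within a period persists until $t\sim1/\nu$ whenever a non-constant $\psi$ exists. In a planar channel the stream function is always such a $\psi$.
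\end{Remark}

\begin{Remark}
The exponential term in Theorem \ref{T:drop}(i) cannot be omitted. If $b$ vanishes on a fixed ball centered at $y$, comparison with the Dirichlet heat kernel bounds $p_T(y,y)$ from below independently of $b$, however large $D$ is. We do not treat time-dependent or non-periodic flows, and we do not claim an $L^1$ estimate at times $T\asymp\Lambda$.
\end{Remark}

\subsection{Preparation of the equations}

Call a function \emph{Neumann} if it is smooth on $\overline\Omega$ and its normal derivative vanishes on $\partial\Omega$. When $|f|$ is periodic we write $\|f\|_p=\av{|f|^p}^{1/p}$. Let $\mathcal H_k$ be the space of $f$ with $f(x+n)=e^{ik\cdot n}f(x)$ for $n\in\Z^m$ and $\|f\|_2<\infty$. It contains $e_k=e^{ik\cdot x}$. Since $b$ is divergence-free and tangent to $\partial\Omega$, Neumann functions satisfy
\begin{equation}\label{E:energy}
\av{Lf}=0\quad(f\in\mathcal H_0),\qquad \Re\av{\bar fLf}=-\|\nabla f\|_2^2\quad(f\in\mathcal H_k).
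\end{equation}
Write $P_T=e^{TL}$. The adjoint of $L$ on $\mathcal H_k$ is $L^*=\Delta+b\cdot\nabla$, and a star will mark any object associated with the flow $-b$.

\begin{Lemma}\label{L:Nash}
The operator $P_T$ is positive and preserves constants and averages. For $f\in\mathcal H_k$, $1\le p\le q\le\infty$ and $0<T\le1$,
\[
\|P_Tf\|_q\le CT^{-\frac d2(\frac1p-\frac1q)}\|f\|_p .
\]
For periodic $f$ and $T\ge1$ we have $\|P_Tf-\av f\|_\infty\le Ce^{-cT}\|f\|_1$.
\end{Lemma}

\begin{proof}
The first sentence follows from the maximum principle and \eqref{E:energy}. Since $|P_Tf|\le P_T|f|$, we may take $k=0$. The drift does not appear in \eqref{E:energy}, so Nash's argument \cite{Nash} gives the $L^1\to L^2$ bound for both $P_T$ and $P_T^*$. Duality and interpolation give the other exponents. For the last claim write $P_T=P_{1/2}P_{T-1}P_{1/2}$ and apply Poincar\'e's inequality to the middle factor.
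\end{proof}

For smooth periodic $F$, the equation $-Lg=F-\av F$ has a unique periodic Neumann solution of mean zero, namely
\begin{equation}\label{E:Poisson}
g=\int_0^\infty(P_sF-\av F)\,ds .
\end{equation}
We will use the abbreviations
\[
\sigma=\sigma(k)=\sqrt{k\cdot Dk},\qquad \kappa=\kappa(k)=\sqrt\Lambda\,\sigma .
\]
Let $\xi_k$ be the function $h_k$ for the flow $b=0$. Then $\|\xi_k-k\cdot x\|_{C^1}\le C|k|$. The difference $\eta_k=h_k-\xi_k$ is periodic and Neumann, has mean zero, and satisfies
\begin{equation}\label{E:eta}
L\eta_k=\zeta_k:=b\cdot\nabla\xi_k-k\cdot\bar b,\qquad \av{\zeta_k}=0,\qquad |\zeta_k|\le C\|b\|_\infty|k| .
\end{equation}
The gradients of $\xi_k$ and $\eta_k$ are orthogonal. Since $\Omega$ is connected, $\nabla\xi_k\not\equiv0$ for $k\ne0$. Hence
\begin{equation}\label{E:Dlow}
\sigma^2=\|\nabla\xi_k\|_2^2+\|\nabla\eta_k\|_2^2\ge c|k|^2,\qquad \|\chi_k\|_{H^1(M)}+\|\eta_k\|_{H^1(M)}\le C\sigma .
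\end{equation}
Finally, $Lh_k+L^*h_k^*=0$. Multiplying by the periodic function $h_k-h_k^*$ and averaging gives $\|\nabla h_k\|_2=\|\nabla h_k^*\|_2$. Thus $b$ and $-b$ have the same $D$ and the same $\Lambda$.

\subsection{Separation into slow modes and the remainder}

Let $Q=[-\pi,\pi]^m$. The Bloch transform $u^k(x)=\sum_{n\in\Z^m}e^{-ik\cdot n}u(x+n)$ takes values in $\mathcal H_k$, commutes with $P_T$, and satisfies
\begin{equation}\label{E:Bloch}
u=\frac1{|Q|}\int_Qu^k\,dk,\qquad \|u\|_{L^2(\Omega)}^2=\frac{|M|}{|Q|}\int_Q\|u^k\|_2^2\,dk,\qquad \|u^k\|_1\le C\|u\|_{L^1(\Omega)} .
\end{equation}
Put $\Pi_q^0f=e_q\av{f\bar e_q}$. By Poisson summation,
\begin{equation}\label{E:ubar}
\bar u^k(T)=\sum_{q\in k+2\pi\Z^m}e^{-(iq\cdot\bar b+q\cdot Dq)T}\,\Pi^0_qu_0^k .
\end{equation}
The slow wavenumbers are those in $\mathcal K=\{k:\kappa(k)\le c_0\}$, where $c_0$ will be small. By \eqref{E:Dlow} we may assume that $\mathcal K$ lies in the interior of $Q$. For $k\in\mathcal K$, Proposition \ref{P:slow} provides an eigenvalue $\lambda(k)$ of $L$ on $\mathcal H_k$ and a rank-one eigenprojection $\Pi_k$. We set $\Pi_k=0$ for $k\notin\mathcal K$ and define
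\begin{equation}\label{E:split}
\ua^k(T)=P_T\Pi_ku_0^k,\qquad \ur^k(T)=P_T(1-\Pi_k)u_0^k .
\end{equation}

\section{Taylor dispersion for the approximate solution via a convergent expansion}\label{S:low}

In this section we prove Theorem \ref{T:main}(i). For periodic $F$ we use the Kato-type norm
\[
\|F\|_*=\Big\|\int_0^1P_s|F|\,ds\Big\|_\infty .
\]
It dominates $\|F\|_1$, and $\|FF'\|_*^2\le\||F|^2\|_*\||F'|^2\|_*$ by the Cauchy--Schwarz inequality.

\subsection{Bounds on the corrector}

\begin{Proposition}\label{P:corr}
For every $k\in\R^m$ we have $\|\chi_k\|_\infty^2+\||\nabla h_k|^2\|_*\le C\kappa^2$.
\end{Proposition}

\subsubsection{Dimensions three and higher}

\begin{proof}[Proof of Proposition \ref{P:corr} for $d\ge3$]
It suffices to prove the two bounds for $\eta=\eta_k$. By \eqref{E:eta} and \eqref{E:Lambda},
\begin{equation}\label{E:zeta}
\|\zeta_k\|_\infty\le C\sigma\Lambda^{\frac{d+2}{2(d-2)}} .
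\end{equation}
Put $s_0=\Lambda^{-2/(d-2)}\le1$, so that $s_0\|\zeta_k\|_\infty\le C\kappa$. We have $\eta=P_{s_0}\eta-\int_0^{s_0}P_s\zeta_k\,ds$. Lemma \ref{L:Nash} and Sobolev's inequality give
\[
\|\eta\|_\infty\le Cs_0^{-\frac{d-2}4}\|\eta\|_{\frac{2d}{d-2}}+C\kappa\le C\kappa .
\]
Next, $2|\nabla\eta|^2=L\eta^2-2\eta\zeta_k$, and so
\[
2\int_0^{s_0}P_s|\nabla\eta|^2ds\le\|\eta\|_\infty^2+2s_0\|\eta\|_\infty\|\zeta_k\|_\infty\le C\kappa^2 .
\]
By Lemma \ref{L:Nash} again, $\int_{s_0}^1P_s|\nabla\eta|^2ds\le C\sigma^2s_0^{1-d/2}=C\kappa^2$.
\end{proof}

\subsubsection{The plane}

Let $d=2$, and let $S_r(y)$ be the open square with center $y$ and half-side $r$. We use four standard facts, none of which involves $b$. The first three hold because $\Omega$ is smooth, periodic, connected and unbounded. The last follows from Fubini's theorem.
\begin{itemize}
\item[(G1)] If $w$ is Lipschitz on $\overline\Omega$ and supported in some $\overline{S_2(y)}$, then $\|w\|_{L^2(\Omega)}\le C\|\nabla w\|_{L^1(\Omega)}$.
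\item[(G2)] Every smooth periodic $f$ on $\overline\Omega$ has an extension $\mathcal Ef\in C^2(\R^2)$ with $\|\mathcal Ef\|_{H^1(S_4(y))}\le C\|f\|_{H^1(M)}$ for all $y$.
\item[(G3)] If $y\in\Omega$ and $r\le1$, the component of $\Omega\cap S_r(y)$ containing $y$ has area at least $cr^2$.
\item[(G4)] Let $f\in C^1(\R^2)$. For each $r$ there is $\rho\in(r,2r)$ such that the oscillation of $f$ on $\partial S_\rho(y)$ is at most $C\|\nabla f\|_{L^2(S_{2r}(y))}$. There is also $\rho\in(1,2)$ with $|f|\le C\|f\|_{H^1(S_2(y))}$ on $\partial S_\rho(y)$.
\end{itemize}

\begin{Lemma}\label{L:max}
Let $S$ be a square of half-side at most $2$, let $v$ be a real Neumann function, and let $F\ge0$ be a constant.
\begin{enumerate}
\item If $-Lv\le F$ in $\Omega\cap S$ and $v\le\ell$ on $\overline\Omega\cap\partial S$, then in $\Omega\cap S$
\[
v\le\ell+CF\,\big|\{v>\ell\}\cap\Omega\cap S\big| .
\]
\item If $F\le-Lv\le3F$ in $\Omega\cap S$ and $|v|\le\ell$ on $\overline\Omega\cap\partial S$, then in $\Omega\cap S$
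\[
|v|\le\ell+C\|\nabla v\|_{L^2(\Omega\cap S)} .
\]
\end{enumerate}
\end{Lemma}

The point of (ii) is that the bound does not depend on $F$.

\begin{proof}
For $a\ge\ell$ let $w_a=(v-a)_+\mathbf 1_S$, $I(a)=\int_\Omega w_a$ and $A(a)=|\{w_a>0\}|$. The drift term integrates to zero against $w_a$, so
\begin{equation}\label{E:level}
\int_\Omega|\nabla w_a|^2=-\int_\Omega w_aLv .
\end{equation}

(i) By (G1) and the Cauchy--Schwarz inequality, $I\le CA\|\nabla w_a\|_{L^2}$. By \eqref{E:level}, $\|\nabla w_a\|_{L^2}^2\le FI$. Hence $I\le CFA^2$, which settles the case $F=0$. If $F>0$, then $I'=-A$ gives $(\sqrt I)'\le-cF^{-1/2}$ almost everywhere on $\{I>0\}$. So $I$ vanishes once $a-\ell\ge C\sqrt{FI(\ell)}$, and $\sqrt{FI(\ell)}\le CFA(\ell)$.

(ii) Part (i) applied to $-v$, with $0$ in place of $F$, gives $v\ge-\ell$. Suppose that $\sup_{\Omega\cap S}v=\ell+2H$ with $H>0$. Part (i) at level $\ell+H$ gives $H\le CFA(\ell+H)$. Then \eqref{E:level} yields
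\[
\int_{\Omega\cap S}|\nabla v|^2\ge FI(\ell)\ge FH\,A(\ell+H)\ge cH^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:corr} for $d=2$]
Here $\kappa=\sigma$. Replacing $k$ by $-k$ if necessary, assume $k\cdot\bar b\ge0$. Fix $x_0\in\Omega$. By \eqref{E:Dlow}, (G2) and (G4) there is a square $S=S_\rho(x_0)$, $1<\rho<2$, with $|\chi_k|\le C\sigma$ on $\overline\Omega\cap\partial S$. Lemma \ref{L:max}(ii), with $v=h_k-k\cdot x_0$ and $F=k\cdot\bar b$, gives $|\chi_k(x_0)|\le C\sigma$. This is the first bound.

Now let $g$ be the mean-zero periodic Neumann solution of $Lg=|\nabla h_k|^2-\sigma^2$. Then
\begin{equation}\label{E:g}
\int_0^1P_s|\nabla h_k|^2ds=P_1g-g+\sigma^2,\qquad \|\nabla g\|_2^2=-\av{g|\nabla h_k|^2}\le\sigma^2\|g\|_\infty .
\end{equation}
It suffices to show that $\|g\|_\infty\le C\sigma^2$. Fix $x_0$ again. By the first bound, $|h_k-h_k(x_0)|\le C_1\sigma$ on $\Omega\cap S_2(x_0)$. On that set the function $H=h_k(x_0)-h_k+2C_1\sigma$ takes values in $[C_1\sigma,3C_1\sigma]$. The function $v=g-\frac12H^2$ satisfies
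\[
-Lv=\sigma^2+(k\cdot\bar b)H\in[F,3F],\qquad F=\sigma^2+C_1\sigma\,k\cdot\bar b .
\]
Choose $S=S_\rho(x_0)$, $1<\rho<2$, so that $|g|\le C\|\nabla g\|_2$ on $\overline\Omega\cap\partial S$. Both the boundary values of $v$ and $\|\nabla v\|_{L^2(\Omega\cap S)}$ are at most $C(\|\nabla g\|_2+\sigma^2)$. Lemma \ref{L:max}(ii) gives the same bound for $|v(x_0)|$, and hence for $|g(x_0)|$. By \eqref{E:g}, $\|g\|_\infty\le C(\sigma\|g\|_\infty^{1/2}+\sigma^2)$. Therefore $\|g\|_\infty\le C\sigma^2$.
\end{proof}

\subsection{Construction of the slow modes}

\begin{Proposition}\label{P:slow}
If $c_0$ is small, then for each $k\in\mathcal K$ there is a Neumann function $\theta_k\in\mathcal H_k$ with $L\theta_k=\lambda(k)\theta_k$, where $\lambda(k)$ has the expansion in Theorem \ref{T:main}(i). It satisfies
\begin{equation}\label{E:slow}
|\lambda(k)+ik\cdot\bar b+\sigma^2|\le C\kappa\sigma^2\le\tfrac12\sigma^2,\qquad \theta_k=e_k\big(1+i\chi_k+O(\kappa^2)\big).
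\end{equation}
The projection $\Pi_kf=\theta_k\av{f\overline{\theta_k^*}}/\av{\theta_k\overline{\theta_k^*}}$ commutes with $P_T$, and
\begin{equation}\label{E:proj}
\|\Pi_k-\Pi_k^0\|_{1\to\infty}\le C\kappa,\qquad \|P_T(1-\Pi_k)\|_{2\to2}\le Ce^{-cT}\quad(T\ge0).
\end{equation}
\end{Proposition}

\begin{proof}
We look for $\theta_k=e^w$, so that we must solve $Lw+\nabla w\cdot\nabla w=\lambda$. (The dot product is bilinear.) The iteration below resembles the one used in \cite{Tev} for quadratic backward stochastic equations.

\textbf{Step 1: A linear estimate.} If $g$ is given by \eqref{E:Poisson}, then
\begin{equation}\label{E:lin}
\|g\|_\infty+\||\nabla g|^2\|_*^{1/2}\le C\|F\|_* .
\end{equation}
The first term is bounded by splitting \eqref{E:Poisson} at $s=1$ and using Lemma \ref{L:Nash}. For the second, apply $\int_0^1P_s\,ds$ to the identity $2|\nabla g|^2=L|g|^2+2\Re\big(\bar g(F-\av F)\big)$.

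\textbf{Step 2: The series.} Put $g_1=ih_k$ and $\lambda_1=-ik\cdot\bar b$. For $n\ge2$ define
\[
F_n=\sum_{j=1}^{n-1}\nabla g_j\cdot\nabla g_{n-j},\qquad \lambda_n=\av{F_n},\qquad -Lg_n=F_n-\lambda_n,
\]
with $g_n$ periodic, Neumann and of mean zero. These are homogeneous polynomials of degree $n$ in $k$, and $\lambda_2=-\sigma^2$. Let $a_n=\||\nabla g_n|^2\|_*^{1/2}$. Proposition \ref{P:corr} gives $a_1\le C\kappa$, and \eqref{E:lin} gives
\[
a_n+\|g_n\|_\infty\le C\sum_{j=1}^{n-1}a_ja_{n-j}\qquad(n\ge2).
\]
Comparison with the Catalan numbers yields $\|g_n\|_\infty\le(C_2\kappa)^n$ for $n\ge2$.

We claim that $\|\nabla g_n\|_2\le\sigma(2C_2\kappa)^{n-1}$. This is an equality for $n=1$. If it holds for all smaller indices, then
\[
|\lambda_n|\le\|F_n\|_1\le(n-1)\sigma^2(2C_2\kappa)^{n-2},\qquad \|\nabla g_n\|_2^2\le\|g_n\|_\infty\|F_n\|_1\le\sigma^2(2C_2\kappa)^{2n-2}.
\]
This proves the claim and the stated bound on $\lambda_n$.

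For small $c_0$, the series $\lambda=\sum_{n\ge1}\lambda_n$ converges, and $\sum_{n\ge2}g_n$ converges in $L^\infty\cap H^1(M)$ to a function of size $O(\kappa^2)$. With $w_N=\sum_{n\le N}g_n$ we have
\[
Le^{w_N}=\Big(\sum_{n\le N}\lambda_n+\sum_{j,l\le N<j+l}\nabla g_j\cdot\nabla g_l\Big)e^{w_N},
\]
and the second sum tends to zero in $L^1$. So $\theta_k=\lim e^{w_N}$ is a weak solution of the Neumann problem $L\theta_k=\lambda\theta_k$, and hence a smooth one. The estimates \eqref{E:slow} follow, since $|\chi_k|\le C\kappa$.

\textbf{Step 3: The complement.} The same construction for $-b$ gives $\theta_k^*$ and $\lambda^*$. Since $\av{\theta_k\overline{\theta_k^*}}=1+O(\kappa)\ne0$, we have $\lambda^*=\bar\lambda$, and $\Pi_k$ commutes with $P_T$. The first bound in \eqref{E:proj} follows from \eqref{E:slow}. If $\Pi_kf=0$, then $|\av{f\bar e_k}|\le C\kappa\|f\|_2$. Poincar\'e's inequality for $f\bar e_k$ then gives
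\[
\|f\|_2\le C\|\nabla f\|_2+C(\kappa+|k|)\|f\|_2 .
\]
For small $c_0$ it follows that $\|f\|_2\le C\|\nabla f\|_2$ on the invariant subspace $\ker\Pi_k$. Now \eqref{E:energy} gives the second bound in \eqref{E:proj}.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}(i)}

Only the comparison with $\bar u$ remains. Let $T\ge1$ and $k\in Q$. By \eqref{E:Dlow}, the terms of \eqref{E:ubar} with $q\ne k$ contribute at most $Ce^{-cT}\|u_0^k\|_1$ in $L^\infty$. If $k\notin\mathcal K$, the term $q=k$ contributes at most $e^{-c_0^2T/\Lambda}\|u_0^k\|_1$. If $k\in\mathcal K$, then \eqref{E:slow} gives
\begin{equation}\label{E:expdiff}
\big|e^{\lambda(k)T}-e^{-(ik\cdot\bar b+\sigma^2)T}\big|\le C\kappa\sigma^2Te^{-\sigma^2T/2}\le C\kappa e^{-\sigma^2T/4}.
\end{equation}
Combining these with \eqref{E:proj}, we find for every $k\in Q$ that
\begin{equation}\label{E:app}
\|\ua^k(T)-\bar u^k(T)\|_\infty\le C\big(\sqrt\Lambda\,\sigma e^{-\sigma^2T/4}+e^{-cT/\Lambda}\big)\|u_0^k\|_1 .
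\end{equation}
The right side is at most $C\sqrt{\Lambda/T}\,\|u_0^k\|_2$, and \eqref{E:Bloch} completes the proof. \qed

\section{Decay of the remainder via resolvent estimates}\label{S:rem}

The remainder is controlled by the following proposition. It extends to all flows the decay estimate that \cite{BCW,CZG} prove for shear flows in the Taylor regime.

\begin{Proposition}\label{P:decay}
For every flow, every $k\in Q$, every $f\in\mathcal H_k$ and every $T\ge0$,
\[
\|P_Tf\|_2\le e^{\pi/2}\exp\big(-c\min\{k\cdot Dk,\Lambda^{-1}\}\,T\big)\|f\|_2 .
\]
\end{Proposition}

We use the following result of Wei \cite[Theorem 1.3]{Wei}. If $H$ is an m-accretive operator on a Hilbert space, and $\|(H-i\omega)f\|\ge\Psi\|f\|$ for all $\omega\in\R$ and all $f$ in its domain, then $\|e^{-TH}\|\le e^{\pi/2-\Psi T}$. It applies to $H=-L$ on $\mathcal H_k$. So it suffices to prove the next lemma.

\begin{Lemma}\label{L:res}
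There is $\eps_0>0$, depending only on $\Omega$, with the following property. Suppose that $k\in Q$, $\omega\in\R$ and $0<\eps\le\eps_0/\Lambda$. Suppose that some $f_0$ in the domain of $L$ on $\mathcal H_k$ has $\|f_0\|_2=1$ and $\|(L-i\omega)f_0\|_2\le\eps$. Then $\sigma^2\le C\eps$.
\end{Lemma}

\subsection{Reduction to the construction of a phase}

Differentiating $e^{-i\omega s}P_sf_0$ in $s$ shows that $\|e^{-i\omega}P_1f_0-f_0\|_2\le\eps$. Let $\theta=P_1f_0/\|P_1f_0\|_2$. This is a Neumann function, and Lemma \ref{L:Nash} and \eqref{E:energy} give
\begin{equation}\label{E:quasi}
L\theta=i\omega\theta+f,\qquad \|\theta\|_\infty\le C,\qquad \|f\|_\infty\le C\eps,\qquad \|\nabla\theta\|_2^2\le C\eps .
\end{equation}
Apply Poincar\'e's inequality on a fixed bounded connected subdomain of $\Omega$ that contains a period cell and its translates by the $m$ unit vectors. There $\theta$ is within $C\sqrt\eps$, in $L^2$, of a constant of modulus one. After multiplying $\theta$ by a phase we may take this constant to be $1$. Comparing the cell with its translates gives $|e^{ik_j}-1|\le C\sqrt\eps$ for each $j$. Since $k\in Q$, we conclude that
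\begin{equation}\label{E:close}
|k|\le C\sqrt\eps,\qquad \|\theta\bar e_k-1\|_{H^1(M)}\le C\sqrt\eps .
\end{equation}

In the next two subsections we construct from $\theta$ a real periodic Neumann function $w$ such that
\begin{equation}\label{E:goal}
\|\nabla h_k+\nabla w\|_2^2\le C\eps,\qquad \|w\|_\infty\le C(1+\kappa),\qquad \|Lw\|_1\le C\eps(1+\kappa).
\end{equation}
One should think of $h_k+w$ as the phase of $\theta$. These bounds imply Lemma \ref{L:res}. Indeed, $\|\nabla w\|_2^2\le\|w\|_\infty\|Lw\|_1$ by \eqref{E:energy}, and so
\[
\kappa^2=\Lambda\|\nabla h_k\|_2^2\le C\Lambda\eps\,(1+\kappa)^2 .
\]
As $\Lambda\eps\le\eps_0$ is small, this forces $\kappa\le1$. Then $\kappa^2\le C\Lambda\eps$, which is the assertion of the lemma.

\subsection{Dimensions three and higher}

Let $\vartheta=\theta e^{-i\xi_k}$. This is periodic and Neumann, and $\|\vartheta-1\|_{H^1(M)}\le C\sqrt\eps$ by \eqref{E:close}. Put $\omega'=\omega+k\cdot\bar b$. Since $L\xi_k=-\zeta_k-k\cdot\bar b$, we have
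\[
L\vartheta=i(\omega'+\zeta_k)\vartheta+R_0,\qquad R_0=fe^{-i\xi_k}-2i\nabla\xi_k\cdot\nabla\vartheta+|\nabla\xi_k|^2\vartheta,\qquad \|R_0\|_1\le C\eps .
\]
Fix a real $\Phi\in C_c^\infty(\mathbb C)$ that equals $\arg z$ for $|z-1|\le\frac12$, and let $\phi=\Phi(\vartheta)$. The chain rule gives
\[
L\phi=(\omega'+\zeta_k)\,a+R,\qquad a=d\Phi(\vartheta)[i\vartheta],\qquad \|R\|_1\le C\eps .
\]
Here $|a|\le C$, and $a=1$ outside the set $E=\{x\in M:|\vartheta-1|>\frac12\}$. By Sobolev's inequality, $|E|\le C\eps^{d/(d-2)}$. Using \eqref{E:zeta} and $\eps\le1/\Lambda$, we get
\[
\|\zeta_k(a-1)\|_1\le C\sigma\Lambda^{\frac{d+2}{2(d-2)}}\,\eps\,\Lambda^{-\frac2{d-2}}=C\kappa\eps .
\]
Set $w=\phi-\eta_k$. Then $Lw=\omega'a+\zeta_k(a-1)+R$. The left side has mean zero and $\av a\ge\frac12$, so $|\omega'|\le C\eps(1+\kappa)$. This proves the third bound in \eqref{E:goal}. The first holds because $h_k+w=\xi_k+\phi$, and the second follows from Proposition \ref{P:corr}.

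\subsection{The plane}

For $d=2$ we cannot afford an exceptional set, because $\zeta_k$ may be arbitrarily large compared with $\sigma$. We show that there is none.

\begin{Lemma}\label{L:nozero}
Let $d=2$. If $\eps_0$ is small, then \eqref{E:quasi} and \eqref{E:close} imply $|\theta\bar e_k-1|\le\frac12$ on $\overline\Omega$. This holds for every $\omega\in\R$.
\end{Lemma}

\begin{proof}
Fix $x_0\in\Omega$. Divide $\theta$ and $f$ by $e_k(x_0)$, so that the goal is $|\theta(x_0)-1|\le\frac12$. By (G2) and \eqref{E:close}, $\theta$ extends to a $C^2$ function on $\R^2$, still called $\theta$, with
\[
\|\theta-1\|_{H^1(S_4(x_0))}\le C\sqrt\eps .
\]
By (G4) there is a square $S=S_\rho(x_0)$, $1<\rho<2$, with $|\theta-1|\le C\sqrt\eps$ on $\partial S$.

\textbf{Step 1: Continuity at the scale $|\omega|^{-1/2}$.} We have $|L\theta|\le C(|\omega|+\eps)$ in $\Omega$. We apply Lemma \ref{L:max}(i) to $\pm\Re\theta$ and $\pm\Im\theta$. Let $\gamma>0$ be a small constant.

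If $|\omega|\le\gamma^2$, the lemma applied on $S$ gives $|\theta(x_0)-1|\le C(\sqrt\eps+\gamma^2)$. If $|\omega|>\gamma^2$, put $r=\gamma|\omega|^{-1/2}<1$. For $y\in\Omega\cap S$, (G4) provides a square centered at $y$, of half-side between $r$ and $2r$, on whose boundary $\theta$ oscillates by at most $C\sqrt\eps$. The lemma applied on that square gives
\begin{equation}\label{E:cont}
|\theta-\theta(y)|\le C(\sqrt\eps+\gamma^2)\qquad\text{on }\Omega\cap S_r(y).
\end{equation}
Fix $\gamma$, and then take $\eps_0$ small, so that both right sides are at most $\frac1{100}$. The first case is then finished, and we assume the second.

\textbf{Step 2: A logarithm of $\theta$.} By the coarea formula,
\[
\int_{1/4}^{1/2}\int_{\{|\theta|=\mu\}\cap S}|\nabla\theta|\,d\mathcal H^1\,d\mu\le\int_S|\nabla\theta|^2\le C\eps .
\]
By Sard's theorem there is a regular value $\mu\in(\frac14,\frac12)$ of $|\theta|$ for which the inner integral is less than $1$. The level set $\{|\theta|=\mu\}\cap\overline S$ is a finite, possibly empty, union of disjoint Jordan curves inside $S$. The image of each curve under $\theta$ has length less than $1<2\pi\mu$. So $\theta$ has a continuous argument on each curve.

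Let $W$ be $\overline S$ with the closed discs bounded by the outermost curves removed. This set is connected, contains $\partial S$, and misses the level set. Hence $|\theta|>\mu$ on $W$. On each removed disc, extend the argument continuously from the boundary, and replace $\theta$ by the function with that argument and modulus $\mu$. The result is a continuous function on $\overline S$ without zeros, so it has a continuous logarithm $Z$. We choose the branch so that
\begin{equation}\label{E:Z}
e^Z=\theta\ \text{ on }W,\qquad \Re Z=\log\mu<-\tfrac12\ \text{ on }\overline S\setminus W,\qquad |Z|\le C\sqrt\eps<\tfrac18\ \text{ on }\partial S .
\end{equation}

\textbf{Step 3: An upper bound for an area.} Fix $\beta\in C_c^\infty(\{\frac18<|z|<\frac12\})$ with $\beta\ge0$ and $\beta=1$ for $\frac3{16}\le|z|\le\frac5{16}$. Define
\[
\Phi(z)=\int_0^{\Im z}\beta(\Re z+is)\,ds .
\]
This function has bounded derivatives, and it vanishes if $|z|\le\frac18$ or $|\Re z|\ge\frac12$. By \eqref{E:Z}, $\Phi(Z)$ vanishes near $\partial S$ and near $\overline S\setminus W$. Extended by zero, it is a compactly supported Neumann function, so $\int_\Omega L\Phi(Z)=0$.

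On $\Omega\cap W$ we have $|\theta|>\frac14$ and $LZ=i\omega+f/\theta-\nabla Z\cdot\nabla Z$. Therefore
\[
L\Phi(Z)=\omega\beta(Z)+O(|f|+|\nabla\theta|^2).
\]
Integrating, we obtain
\begin{equation}\label{E:area}
|\omega|\int_{\Omega\cap S}\beta(Z)\le C\eps .
\end{equation}

\textbf{Step 4: Conclusion.} We claim that $|Z|<\frac14$ on $\Omega\cap S$. Suppose not. Since $\Omega$ is connected and unbounded, each point of $\Omega\cap S$ is joined to $\partial S$ by a path in $\Omega$. So there is $y\in\Omega\cap S$ with $|Z(y)|=\frac14$. Let $O$ be the component of $\Omega\cap S_r(y)$ containing $y$, and let
\[
O'=\{x\in O\cap\overline S:\ |Z(x)-Z(y)|\le\tfrac1{16}\}.
\]
This set contains $y$ and is closed in $O$. By \eqref{E:Z} it lies in $W\setminus\partial S$. On it, $Z-Z(y)$ is the principal logarithm of $\theta/\theta(y)$, which has modulus at most $\frac1{50}$ by \eqref{E:cont}. So $O'$ is also open, and $O'=O$.

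Thus $\beta(Z)=1$ on $O$. Now (G3) and \eqref{E:area} give $c\gamma^2=c|\omega|r^2\le C\eps$, which is false for small $\eps_0$. This proves the claim. In particular $x_0\in W$ and $|\theta(x_0)-1|\le e^{1/4}-1<\frac12$.
\end{proof}

By Lemma \ref{L:nozero}, $\phi=k\cdot x+\arg(\theta\bar e_k)$ is a globally defined phase of $\theta$, with $|\phi-k\cdot x|\le1$. It is Neumann, and by \eqref{E:quasi},
\[
\|\nabla\phi\|_2^2\le C\eps,\qquad L\phi=\omega+R,\qquad R=\Im\Big(\frac f\theta-\frac{\nabla\theta\cdot\nabla\theta}{\theta^2}\Big),\qquad\|R\|_1\le C\eps .
\]
Let $w=\phi-h_k$. Then $Lw$ differs from $R$ by a constant and has mean zero, so $Lw=R-\av R$. Together with Proposition \ref{P:corr}, this gives \eqref{E:goal}. Lemma \ref{L:res} and Proposition \ref{P:decay} are now proved in every dimension. \qed

\subsection{Proof of Theorem \ref{T:main}(ii) and of Theorem \ref{T:drop}}

Use \eqref{E:proj} for $k\in\mathcal K$ and Proposition \ref{P:decay} for $k\in Q\setminus\mathcal K$. In both cases
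\[
\|P_T(1-\Pi_k)\|_{2\to2}\le Ce^{-cT/\Lambda}.
\]
By \eqref{E:Bloch}, this is Theorem \ref{T:main}(ii).

For $T\ge1$, write $P_T(1-\Pi_k)=P_{1/2}\,P_{T-1}(1-\Pi_k)\,P_{1/2}$. Lemma \ref{L:Nash} shows that the same bound holds from $L^1$ to $L^\infty$. Hence \eqref{E:app} holds with $u$ in place of $\ua$. For $j=1,2$, the substitution $k\mapsto(TD)^{1/2}k$ gives
\[
\int_{\R^m}\big(\sigma e^{-\sigma^2T/4}\big)^j\,dk=CT^{-j/2}(T^m\det D)^{-1/2}.
\]
Theorem \ref{T:drop}(i) follows from \eqref{E:Bloch}, with $j=1$ for $p=\infty$ and $j=2$ for $p=2$.

For Theorem \ref{T:drop}(ii), put $\tau=\sqrt{\Lambda/T}$ and $k=s\mathbf e/\sqrt{2T\,\mathbf e\cdot D\mathbf e}$. Then $\sigma^2T=s^2/2$ and $\kappa=|s|\tau/\sqrt2$, so $k\in\mathcal K$ for $|s|\le c_0/\tau$. The characteristic function of $\mathcal F_{T,y}$ is
\[
\varphi_y(s)=\int_\Omega e^{ik\cdot(x-y-\bar bT)}p_T(x,y)\,dx=e^{-ik\cdot(y+\bar bT)}(P_T^*e_k)(y).
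\]
We apply Proposition \ref{P:slow} to the flow $-b$. Since $\chi_k$ and $\chi_k^*$ have mean zero, \eqref{E:slow} gives
\[
\Pi_k^*e_k=(1+O(\kappa^2))\,\theta_k^*,\qquad (1-\Pi_k^*)e_k=O(\kappa).
\]
By \eqref{E:proj} and Lemma \ref{L:Nash}, the second term contributes $O(\kappa e^{-cT})$ uniformly in $y$. So, for $|s|\le c_0/\tau$ and $T\ge1$,
\begin{equation}\label{E:char}
\varphi_y(s)=e^{(\overline{\lambda(k)}-ik\cdot\bar b)T}\big(1+i\chi_k^*(y)+O(\kappa^2)\big)+O(\kappa e^{-cT}).
\end{equation}
With \eqref{E:expdiff}, this gives $|\varphi_y(s)-e^{-s^2/2}|\le C|s|\tau\,(e^{-s^2/8}+e^{-cT})$. Esseen's inequality \cite[Chapter V]{Petrov} states that, for every $s_1>0$,
\[
\sup_z|\mathcal F_{T,y}(z)-\mathcal N(z)|\le C\int_{-s_1}^{s_1}\frac{|\varphi_y(s)-e^{-s^2/2}|}{|s|}\,ds+\frac C{s_1}.
\]
With $s_1=c_0/\tau$, the right side is at most $C(\tau+e^{-cT})\le C\tau$. \qed

\section{Optimality of the onset time via small stagnant regions}\label{S:opt}

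We prove Theorem \ref{T:opt} with a uniform flow that has one small stagnant ball in each period. A particle that enters the ball falls far behind the others. For $d\ge3$ the ball has small capacity, so this happens rarely, and the central limit theorem takes effect only after it has happened many times.

\textbf{Step 1: The flow.} Write $B_r(x)$ for balls and $\mathbf e_1$ for the direction of the pipe. Choose $\psi\in C_c^\infty(B_2(0))$ with $\psi=x_2$ on $B_1(0)$, and let
\[
b_0=\mathbf e_1-(\partial_2\psi,-\partial_1\psi,0,\dots,0).
\]
This field is divergence-free, vanishes on $B_1(0)$, and equals $\mathbf e_1$ outside $B_2(0)$. Fix $x_*\in\Omega$ and $r_0<\frac14$ with $B_{2r_0}(x_*)\subset\Omega$. Define $r$ by $A^2r^{d+2}=D_*$. Then $r\le r_0$ provided $D_*\le r_0^{d+2}A^2$.

Let $b=Ab_0((x-x_*)/r)$ on $B_{2r}(x_*)$, repeated periodically, and let $b=A\mathbf e_1$ elsewhere. Then $\|b\|_\infty\asymp A$ and $\bar b=A$.

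\textbf{Step 2: The corrector.} Let $\chi^*$ be the corrector of $-b$ for $k=1$. In a straight pipe it is Neumann, and
\[
L^*\chi^*=A-b_1,\qquad D=1+\|\nabla\chi^*\|_2^2 .
\]
By \eqref{E:energy} and Sobolev's inequality,
\[
\|\nabla\chi^*\|_2\le C\|A-b_1\|_{\frac{2d}{d+2}}\le CAr^{\frac{d+2}2}.
\]
On $B_r(x_*)$ we have $\Delta\chi^*=A$. So the flux of $\nabla\chi^*$ through $\partial B_\rho(x_*)$ equals $A|B_\rho|$ for $\rho\le r$. The Cauchy--Schwarz inequality and an integration in $\rho$ give $\|\nabla\chi^*\|_2^2\ge cA^2r^{d+2}$. Hence $D\asymp D_*$ and $\Lambda\asymp r^{2-d}$.

The mean of $\chi^*$ over $\partial B_r(x_*)$ exceeds $\chi^*(x_*)$ by $Ar^2/2d$. Thus there are $y_1,y_2\in\Omega$ with
\[
\delta:=\chi^*(y_1)-\chi^*(y_2)\ge\frac{Ar^2}{2d}\ge c\sqrt{\Lambda D}.
\]

\textbf{Step 3: The distribution functions.} By symmetry we may take $\mathbf e=1$. Let $T\ge C\Lambda$ and $|s|\le1$. Subtracting \eqref{E:char} at the two points gives
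\[
\varphi_{y_1}(s)-\varphi_{y_2}(s)=is\Big[\frac{\delta}{\sqrt{2DT}}\,e^{-s^2/2}+O\big(\tau(\tau+e^{-cT})\big)\Big].
\]
For each fixed flow $p_T$ has finite moments, so the left side equals $is\int e^{isz}(\mathcal F_{T,y_2}-\mathcal F_{T,y_1})(z)\,dz$. Divide by $is$, multiply by a fixed nonnegative $\varsigma\in C_c^\infty(-1,1)$ of integral one, and integrate in $s$. Since $\delta/\sqrt{2DT}\ge c\tau$, we obtain
\[
\|\hat\varsigma\|_{L^1(\R)}\,\sup_z|\mathcal F_{T,y_1}(z)-\mathcal F_{T,y_2}(z)|\ge c\tau-C\tau(\tau+e^{-cT}).
\]
The right side is at least $c\tau/2$ when $T/\Lambda$ exceeds a large constant. Then at least one of $\mathcal F_{T,y_1}$ and $\mathcal F_{T,y_2}$ is at distance $c\sqrt{\Lambda/T}$ or more from $\mathcal N$. This proves Theorem \ref{T:opt}. \qed

\end{document}
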